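\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathsf M}
\newcommand{\E}{\mathbb E}
\newcommand{\calC}{\mathcal C}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\mathfrak d}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ns}{n_\star}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\begin{document}

\title[The Anderson operator on 3-manifolds]{Heat semigroup and delocalization:\\ the Anderson operator on 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the high energy eigenfunctions of the Laplacian with white noise potential on a closed 3-dimensional Riemannian manifold. We assume either that no point is self-focal, which holds for generic metrics and in non-positive curvature, or that the noise is strong enough, in which case the manifold is arbitrary. Almost surely, for every $\delta>0$, all normalized eigenfunctions are $O(\lambda^\delta)$ in supremum norm and all spectral gaps are $O(\lambda^{-1/2+\delta})$. Every semiclassical measure is equivalent to the Liouville measure. Under the first assumption the operator is quantum uniquely ergodic. The geodesic flow is not required to be ergodic.
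\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{State of the art}

Let $L$ be the non-negative Laplace--Beltrami operator of a closed connected manifold $M$, and let $\xi$ be a white noise on $M$. The parabolic Anderson model equation
$$(\partial_t+L)u+\xi u=0$$
is the first test case for regularity structures \cite{H} and paracontrolled calculus \cite{GIP}. Bailleul and Bernicot \cite{BB} showed that the heat semigroup can replace Fourier analysis in the latter theory, and solved the equation on surfaces. The 3-dimensional case was taken up in \cite{BBF}. Behind the equation stands the \textbf{Anderson operator} $H=L+\xi$. It was constructed on tori and Euclidean domains in \cite{AC,La,GUZ,MvZ}, and on surfaces in \cite{Mo,BDM}. These works and \cite{MZ} give Weyl's law, heat kernel bounds and Strichartz estimates. They show in what sense $H$ resembles $L$. Our aim is to show that in dimension 3 the eigenfunctions of $H$ are far better behaved than those of $L$.

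For the Laplacian in dimension 3, a normalized eigenfunction with eigenvalue $\lambda$ is $O(\lambda^{1/2})$. This improves to $o(\lambda^{1/2})$ for generic metrics \cite{SZ}, and by a logarithmic factor in non-positive curvature \cite{Be}. A bound $O(\lambda^\delta)$ is conjectured on arithmetic surfaces \cite{IS}, and is false on some hyperbolic 3-manifolds \cite{RS}. Quantum unique ergodicity was conjectured in negative curvature in \cite{RS}, and proved for Hecke eigenfunctions on compact arithmetic surfaces in \cite{Li}.

Random perturbations give more. Chatterjee and Galkowski \cite{CG} obtain quantum unique ergodicity from a non-local perturbation that mixes the eigenspaces. Ingremeau and Vogel \cite{IV} gain a power of $\lambda$ in the supremum bound in negative curvature, with a small random pseudodifferential perturbation. The works closest to ours concern the lattice Anderson model at weak disorder. Quantum diffusion was proved in \cite{ESY,BDH}, and the recent preprint \cite{FV} obtains delocalization, quantum unique ergodicity and GOE statistics in finite volume. We deal here with a single operator, which has to be renormalized, on a space without symmetries.

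\subsection{The resolvent flow}

We describe the method informally. In dimension 3, a wave of frequency $k$ travels a distance of order $1/\gamma$ before it is scattered by a white noise of variance $\gamma$, whatever the value of $k$. Geometry and disorder thus act on the same scale. Perturbation theory sees energy windows of width $k$, which contain about $k^2$ eigenvalues. We need to reach windows of width $k^{-1+\delta}$, and we do so in three steps.

\begin{enumerate}
\item \textbf{Freeze the frequencies of the noise above $K$, with $K$ slightly larger than $k$.} They carry the singularity of the problem. After renormalization they are invisible in windows of width $k$.
\item \textbf{Find the effective medium.} This is a complex function $m$ on $M$ that solves a self-consistent equation. It need not be constant, since it records the geodesic loops.
\item \textbf{Switch on the rest of the noise as a Brownian motion, while switching off $m$.} The kernel of the resolvent $G$ is then almost a martingale.
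\end{enumerate}

Ward's identity alone only just fails to control this martingale. The missing gain comes from the kernel $|G(x,y)|^2$. Seen as an operator, it solves a Riccati equation and has a large spectral gap. This bounds the rows of $G$ in $L^p$ for $p>2$. The argument tolerates a drift that is small by a power of $k$, and this is what allows for curvature and for the errors left by renormalization.

Several ingredients are borrowed. Step (1) uses the exponential transform of \cite{HL,GUZ}. The stability analysis in step (2) follows the Perron--Frobenius scheme of \cite{AEK}. Step (3) is the method of characteristics for random matrices \cite{vSW}, and following $|G|^2$ along the flow is an idea from the theory of band matrices \cite{YY}. The non-commutative Khintchine inequality was applied to the Anderson model in \cite{BDH}. Traces of two resolvents are used to control individual eigenvectors in \cite{CES}.

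\subsection{Eigenfunctions of the Anderson operator}

From now on $M$ is smooth, closed, connected and 3-dimensional, and $\E[\xi(f)^2]=\gamma\int f^2$ with $\gamma>0$. Set $P_t=e^{-tL}$ and $\xi_\eps=P_\eps\xi$. As in \cite{BB}, the counterterm is a function.

\begin{theorem}\label{thm:construction}
Let $c_\eps$ be the deterministic smooth function given by \eqref{eq:counter}. As $\eps\to0$, the operators $H^\eps=L+\xi_\eps+c_\eps$ converge in probability, in the norm resolvent sense, to a self-adjoint operator $H$ that is bounded below and has compact resolvent.
\end{theorem}

This statement is of a familiar kind, and we prove it because we need the estimates behind it. Consider the following condition of absence of self-focal points.
\begin{equation}\tag{NF}
\text{For every $x\in M$, the directions of the geodesic loops at $x$ form a null set of $S_xM$.}
\end{equation}
It holds if $M$ has no conjugate points, and for a residual set of metrics on any manifold \cite{SZ}. Write $\nu_L$ for the Liouville probability measure on $S^*M$, and $\sigma_A$ for the principal symbol of a classical pseudodifferential operator $A$ of order $0$. A \textbf{semiclassical measure} of $H$ is a measure $\nu$ on $S^*M$ such that $\langle\psi_j,A\psi_j\rangle\to\int\sigma_A\,d\nu$ for all such $A$, along some sequence of real normalized eigenfunctions whose eigenvalues tend to infinity.

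\begin{theorem}\label{thm:main}
There is a constant $\gamma_0(M)$ with the following property. Assume that {\rm(NF)} holds, or that $\gamma\ge\gamma_0(M)$. Then the following statements hold almost surely.
\begin{enumerate}
\item \textbf{Complete delocalization.} For every $\delta>0$ there is a random constant $C$ such that every solution of $H\psi=\lambda\psi$ satisfies
$$\|\psi\|_\infty\le C(1+|\lambda|)^\delta\|\psi\|_2.$$
\item \textbf{Gaps.} For every $\delta>0$, the eigenvalues satisfy $\lambda_{j+1}-\lambda_j\le\lambda_j^{-1/2+\delta}$ for large $j$.
\item \textbf{Absence of scars.} Every semiclassical measure satisfies $C^{-1}\nu_L\le\nu\le C\nu_L$, with $C$ depending only on $M$ and $\gamma$.
\item \textbf{Quantum unique ergodicity.} Under {\rm(NF)}, the only semiclassical measure is $\nu_L$.
\end{enumerate}
\end{theorem}

Since $\lambda_j\simeq j^{2/3}$, the exponents in (1) and (2) are optimal up to $\delta$. All four statements fail for the Laplacian on the cubic torus, which satisfies (NF). We make no claim for weak noise on manifolds with self-focal points, and we do not study level statistics.

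Section \ref{sec:calculus} is deterministic and solves the self-consistent equation. Section \ref{sec:renorm} constructs $H$ and deals with the frozen frequencies. Section \ref{sec:flow} studies the flow, and Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. The Wiener chaos estimates are in Appendix \ref{app}.

\medskip

We use the following \textbf{notations}.
\begin{itemize}
\item The pairing $\langle f,g\rangle=\int fg$ is bilinear. The symbol $\|\cdot\|$ is the norm of $L^2$, or of operators on $L^2$. Functions are identified with multiplication operators, and $d$ is the distance $d(x,y)$. The H\"older spaces $\calC^\alpha$ are those of \cite{BB}.
\item An operator $B$ is identified with its kernel, and $B_x=B(x,\cdot)$. The pointwise product of kernels is $B\circ B'$. We write $B^+=B$ and $B^-=\overline B$.
\item The frequency $k$ is a large parameter. We set $\G=(L+1)^{-1}$, $R_+=(L+k^2)^{-1}$ and $N=|L-k^2|+k$.
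\item An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(k^{-D})$ for every $D$. We write $X\prec Y$ if $X\le k^\kappa Y$ w.o.p., for every $\kappa>0$. Our random fields have H\"older norms bounded w.o.p.\ by a power of $k$, so such bounds are uniform in space, by a union bound over a net.
\item If $H'$ is real and self-adjoint and $G=(H'-Z)^{-1}$, with $Z$ a complex function, then the kernel of $G$ is symmetric and we have \textbf{Ward's identity}
\begin{equation}\label{eq:ward}
\im G=G(\im Z)\overline G=\overline G(\im Z)G.
\end{equation}
\end{itemize}

\section{Functional calculus at high energy}\label{sec:calculus}

\subsection{Spectral estimates}

Let $(\phi_j)$ be a real orthonormal basis with $L\phi_j=\mu_j^2\phi_j$. We rely on three classical facts. First, the projector $\Pi_\ell$ on $\{\ell-1\le\mu_j<\ell\}$ satisfies \cite{Ho,So}
\begin{equation}\label{eq:cluster}
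\sum_{\ell-1\le\mu_j<\ell}\big(\phi_j(x)^2+\ell^{-2}|\nabla\phi_j(x)|^2\big)\lesssim\ell^2,\qquad\|\Pi_\ell\|_{2\to4}\lesssim\ell^{1/4}.
\end{equation}
Second, uniformly in $x$,
\begin{equation}\label{eq:weyl}
\sum_{\mu_j\le\mu}\phi_j(x)^2=\frac{\mu^3}{6\pi^2}+O(\mu^2),
\end{equation}
and the remainder is uniformly $o(\mu^2)$ under (NF) \cite[Theorem 1.2]{SZ}. Third, if $A$ is pseudodifferential of order $0$, and $\rho$ is a Schwartz function with $\widehat\rho$ supported close enough to $0$, then
\begin{equation}\label{eq:dg}
k^{-2}\sum_j\rho(\mu_j-k)\langle\phi_j,A\phi_j\rangle\longrightarrow\frac{\mathrm{vol}(M)}{2\pi^2}\int\rho\,\int\sigma_A\,d\nu_L .
\end{equation}
If the closed geodesics form a null set, as they do under (NF), then \eqref{eq:dg} holds whenever $\widehat\rho$ has compact support. See \cite{DG}, \cite[Section 29.1]{Ho} and \cite[Section 1.8]{SV}.

Summing \eqref{eq:cluster} over $\ell$ gives
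\begin{equation}\label{eq:N}
\|(N^{-1})_x\|\lesssim1,\quad\|N^{-1/2}\|_{2\to4}\prec k^{-1/4},\quad\|(R_+)_x\|\lesssim k^{-1/2},\quad\|N^{-1/2}(R_+)_x\|\prec k^{-3/2}.
\end{equation}

\begin{lemma}\label{lem:M}
Let $Z$ be continuous, with $|Z-k^2|\lesssim k$ and $\im Z\gtrsim k$, and let $\M=(L-Z)^{-1}$. The operators $N\M$ and $\M N$, their inverses, and $N^{1/2}\M N^{1/2}$ have norm $O(1)$. One has $\|\M_x\|\lesssim1$, and $\im\M\simeq kN^{-2}$ as quadratic forms. The kernel of $\M-\G$ is continuous, and
\begin{equation}\label{eq:modulus}
|(\M-\G)(x,y)-(\M-\G)(x,x)|\prec k(kd)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Set $z=k^2+ik$ and $R=(L-z)^{-1}$, so that $|R|\simeq N^{-1}$. We have $\|\M\|\lesssim1/k$ and
$$\M=R+R(Z-z)\M=R+\M(Z-z)R.$$
The operator bounds follow, and \eqref{eq:N} and \eqref{eq:ward} give the next two claims. By \eqref{eq:cluster},
$$|(R-\G)(y,x)-(R-\G)(x,x)|\lesssim\sum_\ell\frac{k^2\min(1,\ell d)}{|\ell^2-k^2|+k}\prec k(kd)^{1/2},$$
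$$\|R_x-R_y\|^2\lesssim\sum_\ell\frac{\ell^2\min(1,\ell d)^2}{(|\ell^2-k^2|+k)^2}\lesssim kd .$$
Insert these bounds in $\M-\G=(R-\G)+R(Z-z)\M$ to get \eqref{eq:modulus}.
\end{proof}

We also need Hadamard's parametrix. Let $\jmath(x,\cdot)$ be the volume density in normal coordinates at $x$. Let $\chi$ be a cut-off that equals $1$ near $0$ and is supported below the injectivity radius. For $\re\mu\simeq k$ and $\alpha=\im\mu>0$, set
$$E_\mu(x,y)=\chi(d)\,\jmath^{-1/2}\,\frac{e^{i\mu d}}{4\pi d}.$$
A computation in polar coordinates gives $(L-\mu^2)(E_\mu)_x=\delta_x+O(d^{-1}+ke^{-c\alpha})$, with $c=c(M)>0$. Therefore $R=(L-\mu^2)^{-1}$ satisfies
\begin{equation}\label{eq:hadamard}
\|(R-E_\mu)_x\|\lesssim\frac{1+ke^{-c\alpha}}{k\alpha},\qquad\Big|(R-\G)(x,x)-\frac{i\mu}{4\pi}\Big|\lesssim1+\|R_x\|\,(1+ke^{-c\alpha}).
\end{equation}

\subsection{The self-consistent equation}

Set $m_0=ik/4\pi$.

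\begin{proposition}\label{prop:dyson}
Make the assumption of Theorem \ref{thm:main}. For $k$ large and $\gamma'\in[\gamma,\gamma+1]$, there is a continuous function $m$ with $\|m-m_0\|_\infty\le k/8\pi$, such that $\M=(L-k^2-\gamma'm)^{-1}$ satisfies
$$(\M-\G)(x,x)=m(x).$$
Under {\rm(NF)} one has $\|m-m_0\|_\infty=o(k)$. Moreover, with $v=\im m$, there is $g=g(M,\gamma)>0$ such that
\begin{equation}\label{eq:gap}
\gamma'\re\langle\bar f,(\M\circ\M^\pm)f\rangle\le(1-g)\|f\|^2,
\end{equation}
for all $f$ in the case $+$, and for all $f\perp v$ in the case $-$.
\end{proposition}

\begin{proof}
In this proof, every implicit constant is bounded by $C(\gamma+\gamma^{-1})^C$, with $C$ depending only on $M$. This is also true of the constants in Lemma \ref{lem:M} when $Z=k^2+\gamma'm$ and $\|m-m_0\|_\infty\le k/8\pi$. A quantity is called \emph{small} if it is below the inverse of a suitable constant of that kind.

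\step{1 -- An approximate solution} Let $z_0=k^2+\gamma'm_0$ and $R=(L-z_0)^{-1}$, and set $e(x)=(R-\G)(x,x)-m_0$. By \eqref{eq:hadamard}, $\|e\|_\infty\lesssim1+ke^{-c\gamma}$, with a new $c(M)>0$.

Now assume (NF). Integrate $F(\mu)=(\mu^2-z_0)^{-1}-(\mu^2+1)^{-1}$ against \eqref{eq:weyl}. The main term gives $m_0+O(1)$. The remainder gives $\int|F'(\mu)|\,o(\mu^2)\,d\mu=o(k)$, so $\|e\|_\infty=o(k)$. Under either assumption, $\|e\|_\infty/k$ is thus small for large $k$.

\step{2 -- The gap} Let $m$ be any function with $\|m-m_0\|_\infty\le k/8\pi$ that solves the equation up to an error $\theta k$. We prove \eqref{eq:gap}, with $g\gtrsim1$, for $\theta$ small. Put $T=\M\circ\overline\M$. Ward's identity gives $\gamma'Tv=v(1+O(\theta))$. For $f=v\varphi$, with $\varphi$ real and smooth, we deduce
\begin{align*}
\gamma'\langle f,Tf\rangle&=\gamma'\!\int\varphi^2v\,Tv-\frac{\gamma'}2\iint T(x,y)v(x)v(y)(\varphi(x)-\varphi(y))^2\\
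&\le(1+O(\theta))\|f\|^2-c\gamma'k^2\|[\M,\varphi]\|_\HS^2 .
\end{align*}
Let $R_\alpha=(L-(k+i\alpha)^2)^{-1}$. Since $[\M,\varphi]=-\M[L,\varphi]\M$, we have
$$[R_\alpha,\varphi]=R_\alpha\M^{-1}[\M,\varphi]\M^{-1}R_\alpha .$$
For fixed $\alpha$, Lemma \ref{lem:M} then gives $\|[R_\alpha,\varphi]\|_\HS\lesssim\|[\M,\varphi]\|_\HS$.

One has $|E_{k+i\alpha}|\ge c\alpha$ for $d\le1/\alpha$. Since $M$ is connected, $\iint_{d\le1/\alpha}(\varphi(x)-\varphi(y))^2\ge c\alpha^{-5}\|\varphi-\varphi_M\|^2$, where $\varphi_M$ is the mean of $\varphi$. With \eqref{eq:hadamard} this yields
$$\|[R_\alpha,\varphi]\|_\HS^2\ge\big(c\alpha^{-3}-Ce^{-c\alpha}-Ck^{-2}\big)\|\varphi-\varphi_M\|^2 .$$
Fix $\alpha=\alpha(M)$ large. By density we obtain, for all $f$ and some $g_1\gtrsim1$,
\begin{equation}\label{eq:gap1}
\gamma'\langle\bar f,Tf\rangle\le(1+O(\theta))\|f\|^2-g_1\,\mathrm{dist}(f,\mathbb Cv)^2 .
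\end{equation}
This settles the case $-$.

For the case $+$, write $\re(\M\circ\M)=T-2B$, with $B=\im\M\circ\im\M$. The operator $B$ is non-negative by Schur's product theorem, and $\|B\|\lesssim1$. With $\hat v=v/\|v\|$, Lemma \ref{lem:M} and \eqref{eq:weyl} give
$$\langle\hat v,B\hat v\rangle\gtrsim\|\im\M\|_\HS^2\gtrsim k^2\Tr N^{-4}\gtrsim1 .$$
For $f=a\hat v+f'$ with $f'\perp v$, one has $\langle\bar f,Bf\rangle\ge\frac12|a|^2\langle\hat v,B\hat v\rangle-\|B\|\|f'\|^2$. Subtracting a small multiple of this inequality from \eqref{eq:gap1} gives \eqref{eq:gap}.

\step{3 -- Stability in supremum norm} Step 2 applies to $m_0$. So $1-\gamma'R\circ R$ has an inverse of norm $\lesssim1$ on $L^2$. We show that the same holds on $C(M)$.

The function $\varphi=\chi(d)\jmath^{-1/2}\sin(kd)/(kd)$ equals $1$ at $x$, and $|(L-z_0)\varphi|\lesssim1/d$. Hence $\int|R_x|/d\gtrsim1$. Let $\beta_x=\int\min(|R_x|^2,1)$. The set $\{|R_x|>1\}$ has measure at most $\beta_x$, so the $L^2$ norm of $1/d$ on that set is $\lesssim\beta_x^{1/6}$. Therefore $1\lesssim\beta_x^{1/2}+\beta_x^{1/6}$, that is, $\beta_x\gtrsim1$. As $\gamma'\|R_x\|^2=1+O(\|e\|_\infty/k)$ by \eqref{eq:ward}, we get
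$$|\gamma'(R\circ R)f(x)|\le\gamma'(\|R_x\|^2-\beta_x)\|f\|_\infty+\gamma'\|f\|_1\le(1-g_2)\|f\|_\infty+\gamma'\|f\|_1,$$
with $g_2\gtrsim1$. Together with the $L^2$ bound, this gives $\|f\|_\infty\lesssim\|(1-\gamma'R\circ R)f\|_\infty$. The operator $R\circ R$ is compact on $C(M)$, so the claim follows.

\step{4 -- Conclusion} With $m'=m-m_0$, the equation reads
$$(1-\gamma'R\circ R)m'(x)=e(x)+\gamma'^2\langle m'R_x,\M\,m'R_x\rangle .$$
The last term is $O(\|m'\|_\infty^2/k)$, and has Lipschitz constant $O(\|m'\|_\infty/k)$. The contraction principle gives a solution with $\|m'\|_\infty\lesssim\|e\|_\infty$. Step 2 applies to it with $\theta=0$.
\end{proof}

From now on, implicit constants may depend on $M$ and $\gamma$ in any way.

\section{Renormalization}\label{sec:renorm}

\subsection{Construction of the operator}

Set $J=100$. A centered Gaussian field $\zeta$ is \emph{admissible} if its covariance is $\gamma\sum_ia_iP_{u_i}$, with $u_i\in(0,1]$ and $\sum_i|a_i|\le2^J$. For such a field, define
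$$X=-\G\zeta,\qquad\Xi=|\nabla X|^2-\E|\nabla X|^2,\qquad X'=\G\Xi,\qquad\mathcal P=2\nabla X\cdot\nabla X'+|\nabla X'|^2,$$
and
\begin{equation}\label{eq:counter}
c'[\zeta]=\frac{\E[e^{2X}\mathcal P]}{\E[e^{2X}]},\qquad c[\zeta]=\E|\nabla X|^2+c'[\zeta],\qquad c_\eps=c[\xi_\eps].
\end{equation}
Put $\mathcal Y=e^{2X}(\mathcal P-c'[\zeta])$, $W=X+X'$ and $h=e^W$. Since $LW=-\zeta+\Xi-W$, we have
\begin{equation}\label{eq:conj}
h\,(L+\zeta+c[\zeta])\,h=-\mathrm{div}(h^2\nabla)+q,\qquad q=-h^2W-e^{2X'}\mathcal Y .
\end{equation}
The next statement is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:chaos}
For every $\kappa>0$, the triple $(X,X',\mathcal Y)$ has moments of all orders in $\calC^{1/2-\kappa}\times\calC^{1-\kappa}\times\calC^{-1/2-\kappa}$, uniformly over admissible fields. Moreover $|c'[\zeta]|\lesssim(\min u_i)^{-\kappa}$. For $\eps'\le\eps$, the difference of the triples of $\xi_\eps$ and $\xi_{\eps'}$ is $O(\eps^{\kappa'})$ in each of these norms, for some $\kappa'>0$.
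\end{proposition}

We shall use the interpolation inequality
\begin{equation}\label{eq:q}
|\langle q,F\rangle|\lesssim\|q\|_{\calC^{-3/5}}\|F\|_1^{1/3}\|F\|_{W^{1,1}}^{2/3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
Let $(W,q)\in\calC^{1/3}\times\calC^{-3/5}$. By \eqref{eq:q}, the form $\int h^2|\nabla f|^2+\langle q,f^2\rangle$ is closed and bounded below on $H^1$. Seen as a form in $hf$, it defines an operator with compact resolvent. The resolvent is a locally Lipschitz function of $(W,q)$. By Proposition \ref{prop:chaos}, the pair $(W,q)$ associated with $\xi_\eps$ converges in probability.
\end{proof}

We record two consequences. By the Borel--Cantelli lemma, there is $\kappa_0>0$ such that almost surely, for all small dyadic $\eps$,
\begin{equation}\label{eq:rate}
\|(H-i)^{-1}-(H^\eps-i)^{-1}\|\le\eps^{\kappa_0}.
\end{equation}
Next, $h$ is continuous, so the $L^p$ theory of divergence form operators applies. With \eqref{eq:q}, it shows that $-\mathrm{div}(h^2\nabla)+q+\mu h^2$ is invertible from $W^{1,6}$ to $W^{-1,6}$ for large $\mu$. As $L^2\subset W^{-1,6}$, the eigenfunctions of $H$ satisfy, with a random constant,
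\begin{equation}\label{eq:holder}
\|\psi\|_{\calC^{1/3}}\le C(1+|\lambda|)\|\psi\| .
\end{equation}

\subsection{Freezing the high frequencies}

Given $k$, let $\eps$ be the largest dyadic number with $\eps^{\kappa_0}\le k^{-100}$. Set
$$\sigma=10^{-3},\qquad K=k^{1+6\sigma},\qquad\vartheta=k/K,\qquad s=\big(1-(1-P_{K^{-2}})^J\big)P_{2\eps}.$$
Then $0\le s\le1$ and $s1=1$. In law, $\xi_\eps=V+\zeta$, where $V$ has covariance $\gamma s$, and $\zeta$ is an independent admissible field with covariance $\gamma(1-P_{K^{-2}})^JP_{2\eps}$. Define
$$c_K(x)=\int s(x,y)\G(x,y)\,dy=O(K),\qquad H_0=L+\zeta+c_\eps-\gamma c_K,\qquad S=(H_0+k^2)^{-1},$$
so that $H^\eps=H_0+V+\gamma c_K$.

The kernels $|s|$ and $|s|\G/K$ are bounded by a multiple of $w(x,y)=K^3(1+(Kd)^{-1})e^{-cK^2d^2}$, and $\int w(x,y)\,dy\lesssim1$. We measure oscillations at scale $1/K$ by
$$\omega(f)^2=\iint w(x,y)|f(x)-f(y)|^2,\qquad\|f\|_*=\|f\|+\vartheta^{-1}\omega(f).$$
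One has $\omega(f)\lesssim\min(\|f\|,\|\nabla f\|/K)$.

\begin{proposition}\label{prop:initial}
The following holds w.o.p., for all $\gamma'\in[\gamma,\gamma+1]$. Let $m$ and $\M$ be as in Proposition \ref{prop:dyson}, and set $Z=k^2+\gamma'm$ and $G_0=(H_0-Z)^{-1}$.
\begin{enumerate}
\item[(a)] $\|Sf\|_*\lesssim k^{-2}\|f\|$ and $\|S_x\|_*\lesssim1$.
\item[(b)] $\|(G_0-\M)_x\|\le k^{-2\sigma}$ and $\|G_0\|_{2\to4}\le k^{-2/3}$.
\item[(c)] $G_0=Y+G_0'$, with symmetric kernels such that
$$\sup|G_0'|\le k^{3/4},\quad\|(G_0')_x\|_4\le k^{1/3},\quad\|Y_x\|\le k^{-1/5},\quad\|s^{1/2}(Y_xY_y)\|\le k^{3/5}.$$
\item[(d)] The operator $D_0=s\circ G_0-c_K-m$ satisfies $|\langle f,D_0f'\rangle|\le k^{1-2\sigma}\|f\|_*\|f'\|_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{1 -- The coefficients} Let $\varrho(x)=(\G^2s)(x,x)$. It is bounded in $C^2$, by the diagonal expansion of the heat kernel. Since $|\nabla\phi_j|^2=\mu_j^2\phi_j^2-\frac12L(\phi_j^2)$, we have
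$$\E|\nabla\G V|^2=\gamma\big(c_K-\varrho-\tfrac12L\varrho\big).$$
Proposition \ref{prop:chaos} then gives $|c_\eps-\gamma c_K-c[\zeta]|\prec1$. So $hH_0h=-\mathrm{div}(h^2\nabla)+q$, where $h$ is built from $\zeta$, and $q$ differs from \eqref{eq:conj} by $h^2$ times that function.

The covariance of $\zeta$ is at most $\gamma\min(1,L/K^2)^J$. Write $\mathcal J=(1+L/k^2)^{-J}$. From \eqref{eq:cluster} we get
$$\E X(x)^2\lesssim K^{-1},\qquad\E(\mathcal J\zeta)(x)^2\lesssim k^3\vartheta^{2J},\qquad\int\big|\E[\nabla X(x)\otimes\nabla X(y)]\big|^2dy\lesssim K^{-1}.$$
The last bound gives $\E\,\Xi(\varphi)^2\lesssim K^{-1}\|\varphi\|^2$, which we apply to $\varphi=\G_x$ and $\varphi=\mathcal J_x$. By hypercontractivity, $\|W\|_\infty\prec K^{-1/2}$ and $\|\mathcal JLW\|_\infty\prec k^{1-3\sigma}$. The function $\beta=h^2-1$ equals $2W+O(W^2)$, and $\|\mathcal JL\|_{\infty\to\infty}\lesssim k^2$. Hence
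\begin{equation}\label{eq:beta}
\|\beta\|_\infty\prec K^{-1/2}=k^{-1/2-3\sigma},\qquad\|\mathcal JL\beta\|_\infty\prec k^{1-3\sigma},\qquad\|q\|_{\calC^{-3/5}}\prec1 .
\end{equation}

\step{2 -- The operator $S$} Equip $W^{1,p}$ with the norm $\|\nabla f\|_p+k\|f\|_p$, and let $W^{-1,p}$ be the dual of $W^{1,p'}$. For $p=2$ and $p=6$, the operator $R_+:W^{-1,p}\to W^{1,p}$ is bounded uniformly in $k$. By \eqref{eq:q} and \eqref{eq:beta}, the difference $h(H_0+k^2)h-(L+k^2)$ has norm $\prec K^{-1/2}$ from $W^{1,p}$ to $W^{-1,p}$.

The embeddings $L^2\subset W^{-1,6}$ and $W^{1,6}\subset L^\infty$ have norms $O(1)$ and $O(k^{-1/2})$. So the case $p=6$ gives
\begin{equation}\label{eq:S}
\|(S-R_+)_x\|\prec k^{-1-3\sigma},\qquad\|S_x\|\lesssim k^{-1/2}.
\end{equation}
The case $p=2$ shows that $Sf=hf_1$ with $\|\nabla f_1\|+k\|f_1\|\lesssim\|f\|/k$. Since $\omega(hf_1)\lesssim\|\beta\|_\infty\|f_1\|+\|\nabla f_1\|/K$, statement (a) follows.

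The case $p=2$ also shows that $\pm(h^{-1}Sh^{-1}-R_+)\prec K^{-1/2}R_+$ as forms. The map $B\mapsto s\circ B$ preserves the order and commutes with multiplication by $h$. Also $\|s\circ R_+\|\lesssim K$. Hence
\begin{equation}\label{eq:sS}
\|s\circ(S-R_+)\|\prec K^{1/2}.
\end{equation}

\step{3 -- The energy shell} Write $\mathcal L=h(H_0-Z)h=L-Z+\mathfrak p$, where
$$\mathfrak p(f,f')=\int\beta(\nabla f\cdot\nabla f'-Zff')+\langle q,ff'\rangle .$$
We claim that $|\mathfrak p(f,f')|\prec k^{-3\sigma}$ when $\|N^{1/2}f\|=\|N^{1/2}f'\|=1$.

Such functions satisfy $\|f\|\le k^{-1/2}$ and $\|\nabla f\|\lesssim k^{1/2}$. So the $q$ term is $\prec k^{-1/3}$, and we may replace $Z$ by $k^2$. Split $f=f_l+f_h$ at frequency $2k$, and likewise $f'$. As $\|\nabla f_h\|+k\|f_h\|\lesssim1$, the terms with a high frequency factor are $\lesssim k^{1/2}\|\beta\|_\infty$. For the remaining term, use
$$2(\nabla f_l\cdot\nabla f_l'-k^2f_lf_l')=f_l'(L-k^2)f_l+f_l(L-k^2)f_l'-L(f_lf_l').$$
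Since $\|(L-k^2)f_l\|\lesssim k$, the first two terms contribute $O(k^{1/2}\|\beta\|_\infty)$. By Leibniz's rule and elliptic regularity, $\|\mathcal J^{-1}(f_lf_l')\|_1\lesssim k^{-1}$. So the third term contributes $O(k^{-1}\|\mathcal JL\beta\|_\infty)$. The claim follows from \eqref{eq:beta}. With Lemma \ref{lem:M}, it gives
\begin{equation}\label{eq:shell}
\|N^{1/2}(\mathcal L^{-1}-\M)N^{1/2}\|\prec k^{-3\sigma}.
\end{equation}
Since $G_0=h\mathcal L^{-1}h$, \eqref{eq:N} yields $\|G_0\|_{2\to4}\prec k^{-3/4}$.

\step{4 -- Kernels} Put $F=G_0-S$, $f_x=h(k^2+Z)S_x$ and $f_x^0=(k^2+Z)(R_+)_x$. By \eqref{eq:N}, \eqref{eq:beta} and \eqref{eq:S},
$$\|N^{-1/2}f_x^0\|\prec k^{1/2},\qquad\|N^{-1/2}(f_x-f_x^0)\|\prec k^{1/2-3\sigma}.$$
The resolvent identity gives
$$F_x=h\mathcal L^{-1}f_x,\qquad F(x,y)=\langle(k^2+Z)S_y,S_x\rangle+\langle f_y,\mathcal L^{-1}f_x\rangle .$$
The same formulas hold for $\M-R_+$, with $(1,\M,R_+,f^0)$ in place of $(h,\mathcal L^{-1},S,f)$. Using \eqref{eq:shell}, we obtain
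\begin{equation}\label{eq:F}
\|(G_0-\M)_x\|\prec k^{-3\sigma},\qquad\|F_x\|_4\prec k^{1/4},\qquad\sup|F-(\M-R_+)|\prec k^{1-3\sigma}.
\end{equation}
This completes (b).

Let $Y=S+F\,1_{|F|>k^{3/4}}$. Then $\|Y_x\|^2\prec k^{-1}+k\cdot k^{-3/2}$. The operator $s^{1/2}$ maps $L^1$, $L^{4/3}$ and $L^2$ to $L^2$, with norms $O(K^{3/2})$, $O(K^{3/4})$ and $1$. So $\|s^{1/2}(Y_xY_y)\|\prec k^{1/2+9\sigma}$, and (c) follows.

Finally, write
$$D_0=s\circ(G_0-\M)+\big(s\circ(\M-\G)-ms\big)+(s\circ\G-c_K)+m(s-1).$$
The first two terms have norm $\prec k^{1-3\sigma}$, by \eqref{eq:sS}, \eqref{eq:F} and \eqref{eq:modulus}. The third is symmetric and vanishes on constants, so it contributes $O(K\omega(f)\omega(f'))$. The fourth contributes $O(k\|f\|\omega(f'))$. As $K\vartheta^2=k\vartheta=k^{1-6\sigma}$, we get (d).
\end{proof}

\section{The resolvent flow}\label{sec:flow}

We condition on a realization of $\zeta$ for which Proposition \ref{prop:initial} holds and $\|\zeta\|_\infty$ is bounded by a fixed power of $k$. Let $(V_t)_{0\le t\le\gamma}$ be a Brownian motion with spatial covariance $s$, and set
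$$H_t=H_0+V_t+tc_K .$$
Thus $H_\gamma$ is a realization of $H^\eps$.

We use Burkholder's inequality for martingales $\sum_j\int\Phi_j\,dB^j$ with values in $L^p$ or in the Schatten class $S^p$, for $2\le p<\infty$ \cite{NVW,PX}. It bounds the moments of the supremum of the norm by those of $(\int\mathfrak s_t^2\,dt)^{1/2}$. Here $\mathfrak s$ is the norm of $(\sum|\Phi_j|^2)^{1/2}$ in the first case, and of $(\sum\Phi_j^*\Phi_j+\Phi_j\Phi_j^*)^{1/2}$ in the second. If the trace of the latter sum is bounded by a power of $k$, then taking $p$ large gives the same estimate in operator norm, in the sense of $\prec$.

\subsection{The local law}

Fix $\delta\in(0,\sigma/5]$, and $\gamma'$ with $k^{-2+\delta}\le\gamma'-\gamma\le1$. Let $m$ and $v$ be given by Proposition \ref{prop:dyson}. For $t\in[0,\gamma]$, set
$$r=\gamma'-t,\qquad n=k^2r,\qquad\Lambda=n^{-2/5}+k^{-\sigma},\qquad G=G_t=(H_t-k^2-rm)^{-1}.$$
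The number $n$ is the expected number of eigenvalues in a window of width $kr$. The function $\Lambda$ increases with $t$, and $\Lambda\le2k^{-2\delta/5}$. It\^o's formula gives
\begin{equation}\label{eq:ito}
dG=-G\,dV\,G+GDG\,dt,\qquad D=s\circ G-c_K-m .
\end{equation}
The kernel $\Delta=G_t-G_0$ is continuous. Let $\Pi$ be the projector on $v^\perp$, let $\hat v=v/\|v\|$, and set
$$G'=G-Y,\qquad T^\pm=G\circ G^\pm,\qquad T=T^-,\qquad U^+=T^+,\qquad U^-=\Pi T\Pi .$$

\begin{theorem}\label{thm:local}
There is a constant $C_0$ such that w.o.p., uniformly in $\gamma'$, one has for all $t\le\gamma$
\begin{equation}\label{eq:boot}
\|V_t\|_\infty\le k^2,\qquad\sup|\Delta|\le k\Lambda,\qquad\|U^\pm\|\le C_0+\Lambda^{1/2}/r .
\end{equation}
\end{theorem}

Let $\tau$ be the first time at which one of these bounds is reached, and $\tau=\gamma$ if there is none. We first list what holds for $t\le\tau$.

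By Proposition \ref{prop:initial}(b) and \eqref{eq:ward}, $\im G_0(x,x)=v(x)+O(k^{1-2\sigma})$. So Ward's identity gives $rTv=v+O(k\Lambda)$, and we have
\begin{equation}\label{eq:basic}
\|G\|\lesssim\frac1{kr},\quad\|G_x\|^2\simeq\frac1r,\quad\|T\|_{p\to p}\lesssim\frac1r,\quad\sup|G'|\lesssim k\Lambda,\quad\int_0^\tau\|U^\pm\|\,dt\lesssim1 .
\end{equation}
We have $G=S+SBG$, where the function $B=2k^2+rm-V_t-tc_K$ is $O(k^2)$. Proposition \ref{prop:initial}(a) gives
\begin{equation}\label{eq:star}
\|Gf\|_*\lesssim\|Gf\|+k^{-2}\|f\|,\qquad\|G_x\|_*\lesssim r^{-1/2},\qquad\iint w(a,b)\|G_a-G_b\|^2\lesssim\frac{\vartheta^2}r .
\end{equation}
The last integral is $\int\omega(G_x)^2dx$, by symmetry of $G$.

Set $\dd(x)=\int s(x,y)\Delta(x,y)\,dy$. As $D=D_0+s\circ\Delta$, Proposition \ref{prop:initial}(d) gives
\begin{equation}\label{eq:D}
D=\dd+D',\qquad\|\dd\|_\infty\lesssim k\Lambda,\qquad|\langle f,D'f'\rangle|\lesssim k^{1-2\sigma}\|f\|_*\|f'\|_* .
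\end{equation}
Consequently,
\begin{equation}\label{eq:GDG}
\|(GDG)_x\|\lesssim\Lambda r^{-3/2},\qquad\sup|GDG|\lesssim k\Lambda/r .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We show that w.o.p.\ the inequalities \eqref{eq:boot} are strict up to time $\tau$. For the first one, $\|V_t\|_\infty\prec K^{3/2}$. All processes below are stopped at $\tau$. Bounds are uniform in time, by the maximal inequality on the $O(\log k)$ intervals where $r$ varies by a factor $2$.

\step{1 -- The Riccati equation} We claim that
\begin{equation}\label{eq:riccati}
T^\pm_t=T^\pm_0+\int_0^t(T^\pm)^2+\mathsf F_t,\qquad\|\mathsf F_t\|\prec\Lambda/r .
\end{equation}
The drift in \eqref{eq:ito} contributes kernels bounded by $2|G|\,|GDG|$. They have norm $O(\Lambda/r^2)$, by \eqref{eq:GDG} and Schur's test.

The It\^o correction at $(x,y)$ is $\langle f,sf^\pm\rangle$, with $f=G_xG_y$, whereas $(T^\pm)^2(x,y)=\langle f,f^\pm\rangle$. Since $s1=1$, their difference is at most a constant times
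$$\iint w(a,b)|G_x(a)G_y(a)|\Big(|G_x(b)-G_x(a)|\,|G_y(b)|+|G_x(a)|\,|G_y(b)-G_y(a)|\Big).$$
By \eqref{eq:basic} and \eqref{eq:star}, the first term has integral $O(\vartheta r^{-2})$ in $y$ and $O(r^{-2})$ in $x$. For the second term the roles of $x$ and $y$ are exchanged. Schur's test gives the norm $O(\vartheta^{1/2}r^{-2})$.

The martingale part is made of $\int\Phi_a\,dV(a)\,da$ and its conjugate, with the symmetric kernels $\Phi_a(x,y)=G^\pm(x,y)G(x,a)G(a,y)$. As $s\le1$, its squared square function is dominated by the form
$$\int\|\Phi_af\|^2da=\iint|G(x,a)|^2\,|(G^\pm fG)(x,a)|^2\,dx\,da .$$
Write $G=G'+Y$ in the first factor. The part $G'$ gives at most a constant times
$$k^2\Lambda^2\|G^\pm fG\|_\HS^2\lesssim\Lambda^2r^{-3}\|f\|^2 .$$
For the part $Y$, use $|(G^\pm fG)(x,a)|^2\le(T|f|)(x)\,(T|f|)(a)$ and Schur's test for $|Y|^2$. This gives $k^{-2/5}r^{-2}\|f\|^2$. The trace of the squared square function is $O(K^3r^{-3})$. So the martingale is $\prec\Lambda/r$, which proves \eqref{eq:riccati}.

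Since $\|\Pi T\hat v\|\lesssim\Lambda/r$, we have $\Pi T^2\Pi=(U^-)^2+O(\Lambda^2/r^2)$. So both operators $U=U^\pm$ satisfy \eqref{eq:riccati}. By \eqref{eq:gap}, Proposition \ref{prop:initial}(b) and Schur's test, $\re U_0\le(1-g/2)/\gamma'$ as a form. The solution $\widetilde U=U_0(1-tU_0)^{-1}$ of $\partial_t\widetilde U=\widetilde U^2$ is therefore bounded on $[0,\gamma]$, by a constant which we take as $C_0$. Gronwall's lemma and \eqref{eq:basic} give $\|U-\widetilde U\|\prec\Lambda/r$. This improves the third bound in \eqref{eq:boot}.

\step{2 -- Rows in $L^p$} Let $2<p\le4$ and $\alpha=\frac12-\frac1p$. We claim that
\begin{equation}\label{eq:Lp}
\|G'_x\|_p\prec\Psi_p:=k^{4\alpha/3}+r^{-1/2}(1+\Lambda n^\alpha).
\end{equation}
At time $0$ this follows from Proposition \ref{prop:initial}, by interpolation. Interpolating in \eqref{eq:GDG} gives $\|(GDG)_x\|_p\lesssim\Lambda r^{-3/2}n^\alpha$, whose time integral is $O(\Psi_p)$.

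The bracket of $G(x,y)$ has density $\qq(x,y)=\|s^{1/2}(G_xG_y)\|^2$. Writing $G_xG_y=G'_xG_y+Y_xG'_y+Y_xY_y$, we get
$$\qq(x,y)\lesssim(T|G'_x|^2)(y)+\int|Y_x|^2|G'_y|^2+\|s^{1/2}(Y_xY_y)\|^2 .$$
We estimate each term in $L^{p/2}(dy)$. By \eqref{eq:basic}, $\|G'_a\|_p^2\lesssim k^{4\alpha}r^{-2/p}$, so the second term is $O(k^{-2/5}k^{4\alpha}r^{-2/p})$. The third is at most $k^{-4/5}$ in $L^1$ and $k^{6/5}$ in $L^\infty$, so it obeys the same bound. The time integral of that bound is $O(\Psi_p^2)$.

For the first term, the kernel of $T-U^-$ is $O(1/r)$. The operator $U^-$ has norm $O(1/r)$ on $L^1$, and is controlled on $L^2$ by \eqref{eq:boot}. By interpolation,
$$\big\|T|G'_x|^2\big\|_{p/2}\lesssim r^{-2}+\mathfrak a\,\|G'_x\|_p^2,\qquad\mathfrak a=r^{-1}(r+\Lambda^{1/2})^{4\alpha}.$$
The key point is that $\int_0^\gamma\mathfrak a\,dt\lesssim_p1$. Let $y(t)$ be the $L^\ell(\Omega)$ norm of $\sup_{t'\le t\wedge\tau}\|(G'_{t'})_x\|_p^2$. Burkholder's inequality gives
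$$y(t)\lesssim_\ell\Psi_p(t)^2+\int_0^t\mathfrak a\,y .$$
Hence $y\lesssim_\ell\Psi_p^2$ for every $\ell$. This proves \eqref{eq:Lp}; the net argument is applied to the H\"older continuous kernel $\Delta=G'-G_0'$.

\step{3 -- Entries} By Proposition \ref{prop:initial}(c) and \eqref{eq:Lp} with $p=4$,
$$\qq(x,y)\lesssim\sup_a\|G'_a\|_4^4+k^{8/5}\prec k^{8/5}+r^{-2}+k^2\Lambda^4/r .$$
The time integral of the right hand side is $\prec k^2\Lambda^{5/2}$. Also $|GD'G|\lesssim k^{1-2\sigma}/r$. Therefore
\begin{equation}\label{eq:Delta}
\sup_{x,y}\Big|\Delta_t(x,y)-\int_0^t(G\dd G)(x,y)\Big|\prec k\Lambda^{5/4}.
\end{equation}
Integrate this against $s(x,y)\,dy$. We have
$$\int s(x,y)(G\dd G)(x,y)\,dy=T^+\dd(x)+\int s(x,y)\langle\dd G_x,G_y-G_x\rangle\,dy .$$
The last term is $O(k\Lambda\vartheta/r)$ in $L^2(dx)$, by \eqref{eq:star}. Since $\int\|T^+\|\,dt\lesssim1$, Gronwall's lemma gives
\begin{equation}\label{eq:d}
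\|\dd\|\prec k\Lambda^{5/4}.
\end{equation}

We conclude in two stages. First, $|G\dd G|\le C_1\sup|\Delta|/r$, for some $C_1=C_1(M,\gamma)\ge1$. Set $\nu=\sigma/(8C_1)$. As long as $r\ge k^{-\nu}$, \eqref{eq:Delta} and Gronwall's lemma give
$$\sup|\Delta|\prec k^{C_1\nu}k\Lambda^{5/4}\le k\Lambda^{9/8}.$$
For $r\le k^{-\nu}$, choose $p$ such that $\alpha=\nu/3$. Then \eqref{eq:Lp} reads $\|G'_x\|_p\prec r^{-1/2}$. Interpolating between \eqref{eq:D} and \eqref{eq:d} gives $\|\dd\|_{1/(2\alpha)}\prec k\Lambda^{1+\alpha}$. By H\"older's inequality,
$$|(G\dd G)(x,y)|\lesssim\|\dd\|_{1/(2\alpha)}\|G'_x\|_p\|G'_y\|_p+k\Lambda\,k^{-1/5}r^{-1/2}\prec k\Lambda^{1+\alpha}/r .$$
With \eqref{eq:Delta}, we obtain $\sup|\Delta|\prec k\Lambda^{1+\alpha}$ at all times. This improves the second bound in \eqref{eq:boot}.
\end{proof}

\subsection{Matrix elements}

We now take $\gamma'=\gamma+k^{-2+\delta}$. We write $\ns=k^\delta$ for the final value of $n$, and $I=\im G$.

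\begin{proposition}\label{prop:eth}
Let $A$ be a deterministic real symmetric operator, with $\|A\|\lesssim1$ and $\Tr(A\im\M)=0$. Then w.o.p.\ the quantity $Q=\Tr(IAIA)$ satisfies $rQ\lesssim\ns^{-6/5}$ at time $\gamma$.
\end{proposition}

\begin{proof}
Set $\Phi=\ns^{1/10}r^{1/2}+\ns^{-6/5}$. Stop all processes when $rQ$ reaches $\Phi$, or when \eqref{eq:boot} fails for $\gamma'$ or for one of the $O(\log k)$ parameters $\gamma+2^{-j}\ge\gamma'$. It suffices to prove that $rQ\prec\ns^{-1/50}\Phi$ up to that time.

One has $Q_0\lesssim1$ and $\Tr I\lesssim k$. Since $\delta\le\sigma/5$, one has $\Lambda\Phi^{1/2}\lesssim\ns^{-1}$. By \eqref{eq:ward}, both $G\overline G$ and $\overline GG$ are $\lesssim I/(kr)$. Write $AIA=\sum_j\varphi_j\otimes\varphi_j$, with real $\varphi_j$. Then
\begin{equation}\label{eq:HS}
\|GAG^\pm\|_\HS^2\lesssim\frac Q{(kr)^2},\qquad\sum_j\|G\varphi_j\|^2\lesssim\frac Q{kr},\qquad\sum_j\|\varphi_j\|^2\lesssim k .
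\end{equation}

\step{1 -- The diagonal} Let $u^\pm(x)=(GAG^\pm)(x,x)$. We claim that
\begin{equation}\label{eq:u}
\|u^\pm\|\prec1+(\ns r)^{-1}.
\end{equation}
Write $du^\pm=T^\pm u^\pm\,dt+d\mathsf F^\pm$. The It\^o correction for $u^\pm(x)$ is
$$\iint s(a,b)\,G(x,a)\,(GAG^\pm)(a,b)\,G^\pm(b,x).$$
Replacing $b$ by $a$ in the last two factors gives $T^\pm u^\pm(x)$. The error is $O(r^{-2})$ in $L^\infty$, and $O(\vartheta r^{-2})$ in $L^1$ by \eqref{eq:star}. So it is $O(\vartheta^{1/2}r^{-2})$ in $L^2$.

The drift terms have the form $\langle G_x,DGAG^\pm_x\rangle$, up to conjugation. By \eqref{eq:star}, \eqref{eq:D} and \eqref{eq:HS}, they are $O(\Lambda\Phi^{1/2}r^{-2}+(kr)^{-1})$ in $L^2$. The bracket of the martingale part, in $L^2$, has density at most a constant times
$$\iint|G(x,a)|^2|(GAG^\pm)(a,x)|^2\lesssim\Lambda^2\Phi r^{-3}+k^{-2/5}r^{-2}.$$
Altogether, $\|\mathsf F^\pm\|\prec(\ns r)^{-1}$ and $\|\int r\,d\mathsf F^\pm\|\prec\ns^{-1}$. For $u^+$, \eqref{eq:u} follows from Gronwall's lemma.

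Now let $u=u^-$. We have $r\langle v,u\rangle=\Tr(AI)$. At time $0$ this is $O(k^{1-2\sigma})$, by the assumption on $A$, \eqref{eq:ward} and Proposition \ref{prop:initial}(b). We project the equation on $\hat v$ and on $v^\perp$, using $\|(rT-1)\hat v\|\lesssim\Lambda$ and $\int\|U^-\|\lesssim1$. This gives
$$r|\langle\hat v,u\rangle|\prec\ns^{-1}+\int_0^t\Lambda\|u\|,\qquad\|\Pi u\|\prec1+(\ns r)^{-1}+\int_0^t\frac\Lambda r\|u\| .$$
Let $\mathsf x$ be the supremum in time of $\|u\|/(1+(\ns r)^{-1})$. Since $\Lambda\lesssim\ns^{-2/5}$ and $\int_0^\gamma\Lambda\lesssim k^{-\sigma}\le\ns^{-5}$, these inequalities give $\mathsf x\prec1+\ns^{-2/5}\mathsf x$. Thus $\mathsf x\prec1$.

\step{2 -- The finite variation part of $Q$} The drift is $2\im\sum_j\langle G\varphi_j,DG\varphi_j\rangle$. By \eqref{eq:star}, \eqref{eq:D} and \eqref{eq:HS}, it is $O(\Lambda Q/r+k^{-2})$.

The It\^o correction is a linear combination of the integrals $\iint s(a,b)(GAG^\pm)(a,b)^2$ and their conjugates. By \eqref{eq:star}, these are $\int(u^\pm)^2+O(\vartheta r^{-2})$. By \eqref{eq:u}, they are $\prec1+(\ns r)^{-2}$. Integrate in time and multiply by $r$. The total contribution to $rQ$, including that of $Q_0$, is
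$$\prec\Lambda\Phi+r+\ns^{-2}\lesssim\ns^{-1/10}\Phi .$$

\step{3 -- The martingale part of $Q$} It is $-2\int\im\sum_j\langle(G\varphi_j)^2,dV\rangle$. So its bracket has density at most $4\mathfrak s^2$, with $\mathfrak s=\sum_j\|G\varphi_j\|_4^2$.

At a given time, choose a parameter $\gamma+2^{-j}$ whose remaining time is $r_1\simeq\min(\ns^{3/5}r,1)$. Denote by $G_1$, $I_1$ and $\Lambda_1$ the associated objects at that time. The difference between $I_1$ and its initial value has norm $O(k\Lambda_1)$ from $L^1$ to $L^\infty$, and $O(1/(kr_1))$ on $L^2$. The initial value has norm $O(k^{-1/3})$ from $L^{4/3}$ to $L^4$, by Proposition \ref{prop:initial}(b). By interpolation and \eqref{eq:ward},
$$\|G_1\|_{2\to4}^2\lesssim\frac{\|I_1\|_{4/3\to4}}{kr_1}\lesssim\Lambda_1^{1/2}k^{-1}r_1^{-3/2}.$$
The resolvent identity gives $\|G\varphi\|_4\lesssim\|G_1\|_{2\to4}(\|\varphi\|+kr_1\|G\varphi\|)$. With \eqref{eq:HS}, we obtain
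$$\mathfrak s\lesssim r^{-3/2}\Lambda_1^{1/2}\Big((r_1/r)^{-3/2}+(r_1/r)^{1/2}\Phi\Big).$$
If $\ns^{3/5}r\le1$, then $r_1/r\simeq\ns^{3/5}$ and $\Lambda_1\lesssim\ns^{-16/25}$. Otherwise $1\lesssim r_1/r\lesssim\ns^{3/5}$ and $\Lambda_1\lesssim k^{-\sigma}\le\ns^{-5}$. In both cases,
$$\mathfrak s\lesssim r^{-3/2}\big(\ns^{-61/50}+\ns^{-1/50}\Phi\big)\lesssim r^{-3/2}\ns^{-1/50}\Phi .$$
So the martingale contributes $\prec\ns^{-1/50}\Phi$ to $rQ$.
\end{proof}

\section{The Anderson operator in dimension 3}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\delta\in(0,\sigma/5]$, and let $k^2$ range over the square roots of large integers. Consecutive values of $k^2$ differ by $O(k^{-2})$. By the Borel--Cantelli lemma, any statement about $H^\eps$ that holds w.o.p.\ holds almost surely for all large $k$ in this grid. Here $\eps=\eps(k)$, as in Section \ref{sec:renorm}.

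\step{1 -- Back to the usual resolvent} For $\eta=k(\gamma'-\gamma)$, let $\widehat G_\eta=(H^\eps-k^2-i\eta)^{-1}$. At time $\gamma$, the resolvent identity gives $\|Gf\|\simeq\|\widehat G_\eta f\|$ for all $f$, and also for $f=\delta_x$. Hence $I\simeq\im\widehat G_\eta$ as forms. By Theorem \ref{thm:local} and \eqref{eq:basic}, for each $\eta\in[k^{-1+\delta},k]$ we have w.o.p.
\begin{equation}\label{eq:ll}
\|(\widehat G_\eta)_x\|^2\simeq k/\eta\qquad\text{for all }x\in M .
\end{equation}
From now on $\eta=k^{-1+\delta}$, and $\M$ is the corresponding solution from Proposition \ref{prop:dyson}.

Let $\psi$ be a real normalized eigenfunction of $H$ with large eigenvalue $\lambda$. Choose $k$ in the grid with $|\lambda-k^2|\le\eta$, and set $\psi'=(\lambda-i)(H^\eps-i)^{-1}\psi$. By \eqref{eq:rate}, $\|\psi-\psi'\|\lesssim k^{-98}$. Also $(H^\eps-\lambda)\psi'=(\lambda-i)(\psi-\psi')$. Therefore
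\begin{equation}\label{eq:quasi}
\psi'=\widehat G_\eta f,\qquad\|f\|\lesssim\eta .
\end{equation}

\step{2 -- Delocalization and gaps} By \eqref{eq:ll} and \eqref{eq:quasi}, $\|\psi'\|_\infty\lesssim(k\eta)^{1/2}=k^{\delta/2}$. Average $\psi$ over balls of radius $k^{-6}$, and use \eqref{eq:holder}. This gives $\|\psi\|_\infty\le\|\psi'\|_\infty+C$, with a random $C$, which proves (1).

Suppose that $H^\eps$ has no eigenvalue within distance $\ell\eta$ of $k^2$. Then $\|\widehat G_\eta\|_\HS^2\le2\|\widehat G_{\ell\eta}\|_\HS^2$. This contradicts \eqref{eq:ll} if $\ell$ is a large enough constant. With \eqref{eq:rate}, we get (2).

\step{3 -- Matrix elements} For a bounded deterministic operator $A$, set
$$a_k(A)=\Tr(A\im\M)/\Tr(\im\M).$$
Neither $a_k(A)$ nor $\langle\psi,A\psi\rangle$ changes if the kernel of $A$ is symmetrized. Treating real and imaginary parts separately, we may assume that $A$ is real symmetric. Apply Proposition \ref{prop:eth} to $A'=A-a_k(A)$. By \eqref{eq:quasi},
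$$|\langle\overline{\psi'},A'\psi'\rangle|^2\lesssim\eta^4\|\widehat G_\eta^*A'\widehat G_\eta\|_\HS^2\simeq\eta^2Q=\ns\,rQ\lesssim\ns^{-1/5}.$$
Thus, almost surely, $\langle\psi,A\psi\rangle-a_k(A)\to0$ as $\lambda\to\infty$. We apply this to a countable family of pseudodifferential operators whose symbols are dense in $C(S^*M)$. Every semiclassical measure is then a limit point of the deterministic functionals $a_k$.

\step{4 -- Limit points of $a_k$} Let $B$ be pseudodifferential of order $0$. By Lemma \ref{lem:M},
$$k^{-1}\Tr(B^*B\im\M)\simeq\sum_j\frac{\|B\phi_j\|^2}{(k+\mu_j)^2(1+|\mu_j-k|)^2}.$$
The weight $(1+|\cdot|)^{-2}$ is comparable to its convolution with a non-negative $\rho\ne0$ as in \eqref{eq:dg}. So, as $k\to\infty$, the right hand side lies between two fixed multiples of $\int|\sigma_B|^2d\nu_L$, up to $o(1)$. This proves (3).

Assume (NF), and let $R=(L-k^2-\gamma'm_0)^{-1}$. The trace norm of $\M-R=\gamma'\M(m-m_0)R$ is $\lesssim\|\M\|_\HS\|m-m_0\|_\infty\|R\|_\HS=o(k)$. Since $\Tr\im\M\simeq k$, we may replace $\M$ by $R$ in $a_k$.

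By \eqref{eq:cluster}, the frequencies with $|\mu_j-k|>\ell$ contribute $O(1/\ell)$ to $k^{-1}\Tr(A\im R)$. For bounded $\mu-k$, the multiplier of $k\im R$ converges to a fixed Lorentzian function of $\mu-k$. We approximate it by functions $\rho$ with compactly supported Fourier transform, and apply \eqref{eq:dg}. This gives $a_k(A)\to\int\sigma_A\,d\nu_L$, which proves (4).
\end{proof}

\appendix

\section{Heat kernel and Wiener chaos estimates}\label{app}

We prove Proposition \ref{prop:chaos}. The letter $\kappa$ denotes arbitrarily small exponents, which may change from line to line. We use three standard properties of the heat kernel $p_t$, for $t\le1$; see \cite[Chapter 2]{BGV}.
\begin{itemize}
\item It satisfies Gaussian bounds, and so do its derivatives.
\item In a chart, it differs from the Gaussian kernel of the metric frozen at $x$ by a term that obeys the same bounds with an extra factor $\sqrt t$.
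\item One has $p_t(x,x)=(4\pi t)^{-3/2}(1+ta(t,x))$, with $a$ smooth.
\end{itemize}
We also use that $d^{-\alpha}*d^{-\beta}\lesssim1+d^{3-\alpha-\beta-\kappa}$ for $0<\alpha,\beta<3$.

\step{1 -- Covariances} The covariance of $X$ is
$$C(x,y)=\gamma\sum_ia_i\int_0^\infty te^{-t}p_{t+u_i}(x,y)\,dt .$$
Put $\mathsf A=\nabla_x\nabla_yC$ and $u=\min u_i$. The kernel $C$ is bounded, the function $C(x,x)$ is bounded in $C^2$, and
$$|\nabla^jC|\lesssim(d+\sqrt u)^{1-j-\kappa}\quad(j=1,2,3),\qquad|\nabla\G|\lesssim d^{-2}.$$
In a chart, $\nabla_x\G(x,x+\mathsf h)$ is odd in $\mathsf h$ up to $O(|\mathsf h|^{-1})$, and $\mathsf A(x,x+\mathsf h)$ is even up to $O(|\mathsf h|^{-\kappa})$.

Consider a field in a fixed Wiener chaos whose covariance is $O(d^{-2\beta})$. Tested against $p_t(x,\cdot)$, it has variance $O(t^{-\beta})$. So it has all moments in $\calC^{-\beta-\kappa}$, by hypercontractivity and the Besov embedding \cite[Section 2.3]{BB}. The fields $\nabla X$ and $\Xi$ have covariances $\mathsf A$ and $2|\mathsf A|^2$. This gives the claims on $X$ and $X'$.

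\step{2 -- The exponential} Write $X(x)=I_1(g_x)$, where $I_j$ denotes the multiple Wiener integral of order $j$, and let $f_x=2C(\cdot,x)$. Let $\widetilde{\mathcal P}(x)$ be the value at $x$ of the polynomial $\mathcal P$ evaluated at $X+f_x$, with the function $\E|\nabla X|^2$ kept fixed. The Cameron--Martin formula gives $c'[\zeta]=\E\widetilde{\mathcal P}$. If $\widetilde{\mathcal P}(x)-c'[\zeta](x)=\sum_{j=1}^4I_j(\mathsf p_j(x))$, it also gives
$$\mathcal Y(x)=e^{2C(x,x)}\sum_{j=1}^4\sum_{\ell\ge0}\frac{2^\ell}{\ell!}\,I_{\ell+j}\big(g_x^{\otimes\ell}\otimes\mathsf p_j(x)\big);$$
see \cite{Ja}. Symmetrization does not increase norms, and $|\langle g_x,g_y\rangle|\lesssim1$.

Suppose that a term of $\mathsf p_j$ has covariance $O(d^{-1-\kappa})$. Its contribution of index $\ell$, tested against $p_t(x,\cdot)$, then has $L^2$ norm at most $C^\ell\sqrt{(\ell+4)!}\,(\ell!)^{-1}t^{-1/4-\kappa}$. Hypercontractivity makes the series summable in every $L^p(\Omega)$. So this contribution has all moments in $\calC^{-1/2-\kappa}$.

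\step{3 -- The regular terms} We have $\widetilde{\mathcal P}=2(\nabla X+\nabla f_x)(x)\cdot B+|B|^2$, where $B=B_2+B_1+B_0$ and
$$B_2=\int\nabla_x\G(x,y)\,\Xi(y)\,dy,\qquad B_1=2\int\nabla_x\G(x,y)\,\nabla f_x(y)\cdot\nabla X(y)\,dy,$$
$$B_0=\int\nabla_x\G(x,y)\,|\nabla f_x(y)|^2dy .$$
The quantities $B_0$ and $\nabla f_x(x)=\nabla[C(x,x)]$ are bounded. The covariance of $B_1$ is bounded, and that of $B_2$ is $O(d^{-\kappa})$. So all the terms without a contraction between the two factors have covariance $O(d^{-1-\kappa})$.

The full contractions make up $c'[\zeta]$. They are bounded, except for $\E[\nabla X\cdot B_1]$ and $\E|B_2|^2$. These two are $O(u^{-\kappa})$, by the bound on $\mathsf A$.

Three partial contractions remain. The one in $B_1\cdot B_2$ is the integral of $\nabla X$ against a kernel $O(d^{-2-\kappa})$, so its covariance is bounded. The one in $B_2\cdot B_2$ is the integral of the Wick product of $\nabla X(y)$ and $\nabla X(y')$ against a kernel
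$$O\big(d(x,y)^{-2}d(x,y')^{-2}d(y,y')^{-1-\kappa}\big).$$
Integrating this kernel in $y'$ gives $O(d(x,y)^{-2-\kappa})$. Since $|\mathsf A(y,z)||\mathsf A(y',z')|\le|\mathsf A(y,z)|^2+|\mathsf A(y',z')|^2$, the covariance is $O(d^{-\kappa})$.

\step{4 -- The singular term} The contraction in $\nabla X\cdot B_2$ is a multiple of $\int\mathsf T(x,y)\cdot\nabla X(y)\,dy$, where $\mathsf T=\nabla_x\G\cdot\mathsf A=O(d^{-3-\kappa})$. Only points $y=x+\mathsf h$ close to $x$ need care. We work in a chart, with an even cut-off in $\mathsf h$, and split
$$\nabla X(x+\mathsf h)=\nabla X(x)+\big(\nabla X(x+\mathsf h)-\nabla X(x)\big).$$
By Step 1, $\mathsf T$ is odd in $\mathsf h$ up to $O(|\mathsf h|^{-2-\kappa})$. So its integral in $\mathsf h$ is bounded, and the first part has covariance $O(d^{-1-\kappa})$.

For fixed $\mathsf h$, the covariance of the increment at two points $x,x'$ is at most a constant times
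$$|\mathsf h|^{2\kappa_1}\sum_{\mathsf h_1,\mathsf h_2\in\{0,\mathsf h\}}d(x+\mathsf h_1,x'+\mathsf h_2)^{-1-2\kappa_1-\kappa},$$
for any small $\kappa_1>\kappa$. This follows by interpolating between the bounds on $\mathsf A$ and $\nabla\mathsf A$. We apply Step 2 for each $\mathsf h$, and then Minkowski's inequality. This concludes, since $|\mathsf h|^{-3-\kappa+\kappa_1}$ is integrable.

\step{5 -- Differences} The joint covariances of $\xi_\eps$ and $\xi_{\eps'}$ are $\gamma P_u$, with $u\in\{2\eps,\eps+\eps',2\eps'\}$. Changing $u$ within that set changes $p_{t+u}$ by a term that obeys the same bounds with an extra factor $(\eps/t)^{\kappa/2}$. So the corresponding differences of kernels satisfy all the estimates of Step 1, with a larger $\kappa$ and an extra positive power of $\eps$. Each term in Steps 2 to 4 is multilinear in these kernels and in the field, apart from the factor $e^{2C(x,x)}$, which is Lipschitz in $C$. We replace one factor at a time, at a cost $O(\ell+1)$ in the term of index $\ell$. This gives the rate $\eps^{\kappa'}$. \qed

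\end{document}
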